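\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\usepackage[text={6.3in,8.5in},centering,letterpaper]{geometry}

\def\zz{{\mathbb Z}}
\def\qq{{\mathbb Q}}
\def\cc{{\mathbb C}}
\def\rr{{\mathbb R}}
\def\kk{{\mathbb K}}
\def\cs{\mathbin{\#}}
\def\mm{{\mathfrak m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{Concordance of generic fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} A fibered knot is called generic if its Alexander polynomial is irreducible and the roots satisfy only those multiplicative relations that are forced by symmetry. We prove that topologically concordant generic fibered knots are isotopic. More generally, a connected sum of generic fibered knots is slice if and only if the summands cancel in pairs. In particular, the slice--ribbon conjecture holds for such sums.
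\end{abstract}

\maketitle

\section{Introduction}

For an oriented knot $K\subset S^3$, let $-K$ denote its mirror image with the orientation reversed. Knots $K$ and $J$ are {\it concordant} if $K\cs -J$ is {\it slice}, which for us means that it bounds a locally flat disk in $B^4$. The signature function is a concordance invariant, and Livingston~\cite{livingston} determined exactly which functions it can be. It is far from deciding when two knots are concordant. For instance, each monic Alexander polynomial of degree greater than two belongs to infinitely many fibered knots~\cite{morton}, and these have only finitely many signature functions among them.

Here we decide the question for fibered knots whose Alexander polynomial is typical. Call a symmetric integer polynomial of degree $2g>0$ {\it generic} if it is irreducible and its roots $\alpha_1^{\pm1},\ldots,\alpha_g^{\pm 1}$ have the property that
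$$\alpha_1^{n_1}\cdots\alpha_g^{n_g}=1 \quad\text{only if}\quad n_1=\cdots=n_g=0.$$
A fibered knot is {\it generic} if its Alexander polynomial is.

\begin{theorem}\label{thm:main} Let $K_1,\ldots,K_r$ be generic fibered knots, and let $K=K_1\cs\cdots\cs K_r$. The following are equivalent.
\begin{enumerate}
\item $K$ bounds a locally flat disk in a topological homology $4$--ball.\vskip.05in
\item $K$ is a ribbon knot.\vskip.05in
\item The summands can be grouped into pairs $\{K_i,K_j\}$, $i\ne j$, with $K_j$ isotopic to $-K_i$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor} Let $K$ be a generic fibered knot. Every fibered knot of genus at most that of $K$ that is concordant to $K$ is isotopic to $K$. The concordance order of $K$ is two if $K=-K$ and is infinite otherwise.
\end{corollary}

The hypothesis is usually satisfied. For $g\ge2$, suppose that the Galois group is the full group of signed permutations of the roots. This group is nonabelian and acts irreducibly on $\qq^g$, so there are no relations. By Hilbert's irreducibility theorem, this is the case for almost all monic Alexander polynomials of degree $2g$. The knots $4_1$, $6_2$, $6_3$, $7_6$ and $7_7$ are generic.

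We recall what was known. Casson and Gordon~\cite{casson-gordon} proved that the closed monodromy of a fibered homotopy-ribbon knot extends over a handlebody. From this, Miyazaki~\cite{miyazaki} deduced that (2) implies (3), for a class of prime fibered knots that includes ours. Such results have been used to produce possible counterexamples to the slice--ribbon conjecture~\cite{abe-tagami, baker}. For instance, Abe and Tagami found distinct fibered knots with the same $0$--surgery as $6_3$ whose difference is not ribbon. By Theorem~\ref{thm:main}, it is not slice. Theorems asserting that slice implies ribbon have mostly concerned explicit families, such as sums of $2$--bridge knots in the smooth category~\cite{lisca}. Our argument does not apply to prime fibered knots with reducible Alexander polynomial, and it does not settle the conjecture for all fibered knots.

The difficulty with an arbitrary slice disk is that the knot group need not map onto the disk group, even on the level of Alexander modules; see~\cite{park-powell}. We proceed in three steps. First, each summand has a higher-order Alexander module that is simple, so duality forces the modules of two summands to be isomorphic. Second, an isomorphism of least complexity is supported on a finitely generated subgroup of the disk group that has the rational homology of either fiber in degree one. Third, this subgroup gives an algebraic correspondence between the character varieties of the two fibers, and we show that the correspondence comes from a homeomorphism.

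The duality argument is that of Cochran, Orr and Teichner~\cite{cot}. The complexity used in Section~\ref{sec:support} is a version of one due to Hughes~\cite{hughes} and to Dicks, Herbera and S\'anchez~\cite{dhs}; see also~\cite{jl}. The idea of passing from a character variety to the curve complex by means of valuations is taken from March\'e and Simon~\cite{marche-simon}.

\section{Definition of the Magnus module}

Let $\Gamma$ be a residually torsion-free nilpotent group, and let $\Gamma_k$ be its rational lower central series. Given a bi-invariant ordering of $\Gamma$, the formal sums $\sum c_\gamma\gamma$, $c_\gamma\in\cc$, with well-ordered support form a skew field. Let $D(\Gamma)$ be the smallest skew subfield containing $\cc\Gamma$. By Hughes~\cite{hughes}, $D(\Gamma)$ does not depend on the ordering. Thus automorphisms of $\Gamma$ act on it, and $D(\Lambda)\subset D(\Gamma)$ for subgroups $\Lambda$. If $\Gamma$ is nilpotent, $D(\Gamma)$ is the Ore field of fractions of $\cc\Gamma$.

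Let $\Sigma$ be a compact oriented surface of genus $g\geq 1$ with one boundary component. Let $F=\pi_1(\Sigma)$, and let $\lambda\in F$ be the boundary loop. Let $\varphi$ be an orientation-preserving homeomorphism fixing the boundary. We call $\varphi$ {\it generic} if its characteristic polynomial on $H_1(\Sigma)$ is generic. All positive powers of $\varphi$ are then generic.

A {\it coefficient system} for $\varphi$ consists of a group $\Gamma$ as above, an automorphism $\tau$ of $\Gamma$, and a homomorphism $F\to\Gamma$ that intertwines $\varphi$ with $\tau$ and is injective on $H_1(\,\cdot\,;\qq)$. Write $D=D(\Gamma)$, and let $I(F)\subset\cc F$ be the augmentation ideal. The {\it Magnus module} is the left $D$--vector space
$$E=D\otimes_{\cc F}I(F),\qquad\text{with the operator}\qquad t(d\otimes x)=\tau(d)\otimes\varphi(x).$$
A basis of $F$ identifies $E$ with the row vectors $D^{2g}$. Then $t(v)=\tau(v)A$, where $A\in GL_{2g}(\zz F)$ is the Fox Jacobian of $\varphi$. The augmentation of $A$ is the action $\varphi_*$ on homology. The kernel of the map $\partial(d\otimes x)=dx$ is
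$$V=H_1(\Sigma;D),\qquad \dim V=2g-1.$$
A subspace is {\it stable} if it is preserved by some positive power of $t$.

\section{Proof of sufficiency}

Each knot $K_i\cs-K_i$ is ribbon, so (3) implies (2), and (2) clearly implies (1). The rest of the paper shows that (3) is necessary.

Corollary~\ref{cor} follows from the theorem. If $J$ is concordant to $K$, then the Fox--Milnor condition shows that the irreducible polynomial $\Delta_K$ divides $\Delta_J$. If $J$ is fibered of no greater genus, the two polynomials agree, and the theorem applies to $K\cs-J$. For the order, apply it to multiples of $K$.

\section{Proof of necessity}

\subsection{Background} We begin with four lemmas that are known.

\begin{lemma}\label{lem:approx} The quotient maps extend to an embedding of $D(\Gamma)$ in $\prod_k D(\Gamma/\Gamma_k)\big/\bigoplus_k D(\Gamma/\Gamma_k)$.
\end{lemma}
\begin{proof} Compare~\cite{eizenbud-lichtman}. Order $\Gamma$ so that every $\Gamma_k$ is convex. The series whose support meets each coset of $\Gamma_k$ in a finite set form a ring $O_k$, which maps to the series over $\Gamma/\Gamma_k$. A nonzero element of $O_k$ has only one term in its lowest coset of $\Gamma_l$ once $l$ is large, so it is invertible in $O_l$. Thus the increasing union of the $O_k$ is a skew field, and it contains $D(\Gamma)$.
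\end{proof}

Hence finitely many equations and inequations over $D(\Gamma)$, which may involve $\tau$, continue to hold over $D(\Gamma/\Gamma_k)$ for large $k$. The lemma also shows that the involution $\gamma\mapsto\gamma^{-1}$ extends to $D(\Gamma)$.

\begin{lemma}\label{lem:duality} Let $\mathcal R$ be a principal ideal domain with involution, possibly noncommutative, with quotient field $\mathcal Q$. Take twisted coefficients in $\mathcal R$, compatibly with the involution.
\begin{enumerate}
\item If $X$ is a compact oriented $3$--manifold with $H_*(X;\mathcal Q)=0=H_*(\partial X;\mathcal R)$, then $H_1(X;\mathcal R)$ has a nonsingular linking form. Codimension zero inclusions preserve these forms.
\item If $W$ is a compact oriented $4$--manifold with $H_*(W;\mathcal Q)=0$, then the kernel $P$ of $H_1(\partial W;\mathcal R)\to H_1(W;\mathcal R)$ satisfies $P=P^\perp$.
\end{enumerate}
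\end{lemma}
\begin{proof} These are the consequences of Poincar\'e duality and the universal coefficient theorem given in~\cite[Theorems 2.13 and 4.4]{cot}. The proofs use only the stated hypotheses.
\end{proof}

From now on, a {\it curve} is an isotopy class of essential, nonperipheral, simple closed curves in $\Sigma$. Let $\mathcal A$ be the coordinate ring of the $SL_2(\cc)$ character variety $\mathcal X$ of $F$, and let $z=\tr\lambda\in\mathcal A$. If $g\geq 2$, a pants decomposition $P$ consists of $k=3g-2$ curves, and $\dim\mathcal X=2k+1$. Write $\cc(z,P)$ for the field generated by $z$ and the traces of the curves in $P$.

\begin{lemma}\label{lem:char} Suppose $g\ge2$.
\begin{enumerate}
\item $\mathcal A$ is a unique factorization domain with units $\cc^\times$, and $\mathcal X$ is smooth where $z\ne2$. The products of traces over families of disjoint curves, with repetition allowed, form a basis of $\mathcal A$ over $\cc[z]$.
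\item The map $\mathcal X\to\cc^{k+1}$ given by $z$ and the traces of $P$ is onto. Once an eigenvalue is chosen for each curve of $P$, twisting along these curves gives an action of a $k$--dimensional torus on the geometric generic fiber. It is transitive with finite stabilizer. In particular, $\cc(z,P)$ is algebraically closed in $\Frac\mathcal A$.
\end{enumerate}
\end{lemma}
\begin{proof} The ring $\mathcal A$ consists of the invariants of a connected semisimple group in the factorial ring $\cc[SL_2^{2g}]$. Characters with $z\ne 2$ are irreducible, hence smooth points. For the basis, see~\cite{przytycki-sikora, charles-marche}. For (2), any three traces are realized by a representation of a pair of pants with noncentral boundary values, and noncentral matrices of equal trace are conjugate. For generic traces this representation is unique up to conjugacy, and the gluings are parametrized by the centralizers.
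\end{proof}

\begin{lemma}\label{lem:mcg} Suppose $g\geq2$, and consider homeomorphisms up to free isotopy.
\begin{enumerate}
\item An isomorphism between the curve complexes of two copies of $\Sigma$ is induced by a unique homeomorphism.
\item A generic $\varphi$ has no periodic curves. If $\psi^m=\varphi^m$ for some $m\ge1$ and $\psi_*=\varphi_*$, then $\psi=\varphi$.
\end{enumerate}
\end{lemma}
\begin{proof} Part (1) is Ivanov's theorem~\cite{ivanov}. A periodic curve would give a proper nonzero subspace of $H_1(\Sigma;\qq)$ invariant under a power of $\varphi$. So $\varphi$ is pseudo-Anosov, and $\langle\varphi\rangle$ has finite index in the centralizer of $\varphi^m$~\cite{ivanov-book}. The element $\psi\varphi^{-1}$ lies in this centralizer and acts trivially on homology. It therefore has finite order, and so is trivial.
\end{proof}

\subsection{Stable subspaces} In this subsection $\varphi$ is generic and $g\ge2$.

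\begin{lemma}\label{lem:abelian} If $\Gamma$ is abelian, every proper stable subspace of $V$ has dimension at most one.
\end{lemma}
\begin{proof} Let $U\subset V$ be stable of dimension $k\geq1$. We pass to powers of $t$ without comment. Represent $U$ by a decomposable $k$--vector $\omega$ whose coordinates are relatively prime elements of $\cc\Gamma$. Then
\begin{equation}\label{eq:plucker} \partial\omega=0\qquad\text{and}\qquad t\omega=c\gamma\,\omega,\quad c\in\cc^\times,\ \gamma\in\Gamma,\end{equation}
where $\partial$ denotes contraction. Let $H\subset\Gamma$ consist of the elements having a nonzero power in $H_1(F)$. Split $\omega$ into components according to the cosets of $H$. The operator $(c\gamma)^{-1}t$ permutes these finitely many components. The top component, for an ordering of $\Gamma/H$, is decomposable and is killed by $\partial$. Replacing $\omega$ by a translate of it, we may assume that~\eqref{eq:plucker} holds with $\omega\ne0$ defined over $\cc H$ and $\gamma\in H$.

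Index the eigenvalues of $\varphi_*$ by $i\in\{\pm1,\ldots,\pm g\}$, with $\alpha_{-i}=\alpha_i^{-1}$. Let $e_i\in H_1(F;\cc)$ be eigenvectors, and write $x_i$ for $e_i$ viewed as a linear function on $H^1(F;\cc)$. Sending $h\in H$ to the function $\exp(h)$ turns $\omega$ into an entire function on $H^1(F;\cc)$ with values in $\bigwedge^kH_1(F;\cc)$. To lowest order at the origin, $\gamma=1$, the matrix $A$ is $\varphi_*$, and $\partial e_i=x_i$. In particular, $\partial\omega=0$ gives $\omega(0)=0$.

Since $H_1(F;\qq)$ is irreducible, distinct elements of $H$ restrict to distinct linear functions on each coordinate axis. Distinct exponentials are linearly independent, so $\omega$ does not vanish identically on the $x_i$--axis. Let $x_i^{a_i}v_i$ be its lowest term there, with $a_i\ge1$. By~\eqref{eq:plucker}, $v_i$ is a decomposable eigenvector of $\varphi_*$. The eigenvalues are distinct, so $v_i$ is a multiple of $\bigwedge_{j\in S_i}e_j$ for a $k$--element set $S_i$. Moreover,
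$$i\notin S_i\qquad\text{and}\qquad c=\alpha_i^{a_i}\prod_{j\in S_i}\alpha_j.$$
Thus $c$ is a monomial in the independent numbers $\alpha_1,\ldots,\alpha_g$. For $i>0$, the formula for $i$ shows that the exponent of $\alpha_i$ is nonnegative, and the formula for $-i$ shows that it is nonpositive. Hence $c=1$ and all $a_i=1$. For $i>0$ it also follows that
$$S_i=\{-i\}\cup\{\pm j: j\in P_i\},\qquad P_i\subset\{1,\ldots,g\}\setminus\{i\}.$$

The linear part of $\omega$ is therefore $\sum x_iv_i$, and this is decomposable for all $x$. So any two of the sets $S_i$ differ by the exchange of at most one element. Suppose $1<k<2g-1$. Then there are $j\in P_1$ and $l\in\{2,\ldots,g\}\setminus P_1$. Comparing $S_l$ and $S_j$ with $S_1$ gives $j\in P_l$ and $l\notin P_j$. But then both $j$ and $-l$ lie in $S_l\setminus S_j$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:simple} Suppose that $H_1(\Gamma;\qq)$ is finite-dimensional.
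\begin{enumerate}
\item Every proper stable subspace of $V$ has dimension at most one.
\item Let $\mathfrak h\subset H_1(\Gamma;\qq)$ be a $\tau$--invariant subspace meeting $H_1(F;\qq)$ trivially, and let $F'\subset\Gamma$ be a subgroup whose homology maps into $\mathfrak h$. Give $D^n$ the operator $t(v)=\tau(v)uA'$, where $u\in\Gamma$ and $A'\in GL_n(\cc F')$. Then every linear map $V\to D^n$ that commutes with $t$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof} For (1), put $\mathfrak h=0$. We show that a counterexample to either statement specializes to the abelian group $\Gamma_0=H_1(\Gamma;\cc)/(\mathfrak h\otimes\cc)$. In (2), we allow the map to commute with $t$ only up to a factor in $\cc^\times$.

By Lemma~\ref{lem:approx} we may take $\Gamma$ nilpotent. We then enlarge it to its complex Malcev completion, regarded as a discrete group. The kernel of $\Gamma\to\Gamma_0$ has a finite $\tau$--invariant central series with factors isomorphic to $\cc$. By induction, it suffices to divide out one central subgroup $Z\cong\cc$ on which $\tau$ acts by a scalar $\beta$.

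Embed the group ring of $Z$ in $\cc[[\xi]]$ by $y\mapsto e^{y\xi}$, and take the order of vanishing. Since $\cc[\Gamma/Z]$ is a domain, the minimum over the cosets of $Z$ defines a valuation on $\cc\Gamma$, and hence on $D$. This valuation is discrete and $\tau$--invariant, with residue field $D(\Gamma/Z)$. For $1\neq\zeta\in Z$, the element $\varpi=\zeta-1$ is a central uniformizer, and $\tau(\varpi)/\varpi$ has residue $\beta$.

Let $O$ be the valuation ring. For a subspace $U\subset D^{2g}$, the module $U\cap O^{2g}$ is a free summand of $O^{2g}$. Its reduction has the same dimension as $U$, and is stable if $U$ is. The reduction of $V$ is the corresponding space for $\Gamma/Z$. A nonzero map $V\to D^n$, multiplied by a suitable power of $\varpi$, has a nonzero reduction. The reduction again commutes with $t$ up to a scalar.

Over $\Gamma_0$, statement (1) is Lemma~\ref{lem:abelian}. In (2), $A'$ has become a complex matrix, so $D^n$ has a complete flag of invariant subspaces. A nonzero map would give $V$ an invariant subspace of dimension $2g-2\geq2$, contrary to Lemma~\ref{lem:abelian}.
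\end{proof}

\subsection{Supports}\label{sec:support}

We define terms and expressions recursively. A {\it term} is a formal product $c\,y_1^{-1}\cdots y_m^{-1}\gamma$, where $c\in\cc^\times$, $\gamma\in\Gamma$, $m\ge0$, and the $y_j$ are expressions with nonzero value in $D(\Gamma)$. An {\it expression} is a finite formal sum of terms. Group elements can be moved to the right by conjugation, so every element of $D(\Gamma)$ is the value of an expression. The {\it letters} of an expression are the group elements that occur in it at any depth.

Let $\omega$ now denote the first infinite ordinal and $\oplus$ the natural sum of ordinals. Define {\it sizes} by
$$|c\,y_1^{-1}\cdots y_m^{-1}\gamma|=\bigoplus_j\omega^{|y_j|},\qquad |T_1+\cdots+T_l|=\bigoplus_i\omega^{|T_i|}.$$
The size of an element of $D(\Gamma)$ is the least size of an expression for it. It is unchanged under multiplication by group elements. An expression is {\it reduced} if its first term has $\gamma=1$ and all its inner expressions are reduced. By induction, each nonempty expression can be rewritten, with no change of size, as a reduced expression times a group element.

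Let $\Lambda\subset\Gamma$, and let $\chi\colon\Lambda\to\rr$ be a homomorphism with kernel $N$. Then $D(\Lambda)$ is the Ore field of the graded ring $D(N)*\chi(\Lambda)$. Each of its elements expands as a well-ordered series of homogeneous {\it components}, each lying in some $D(N)\gamma$. If $\chi$ is monotone for the ordering of $\Lambda$, this expansion just groups the terms of the original series by their degree.

\begin{lemma}\label{lem:size} Let $y$ be an expression with letters in $\Lambda$. Every component of its value has size at most $|y|$. If $y$ is reduced and $\chi$ is nonzero on some letter, every component has size less than $|y|$.
\end{lemma}
\begin{proof} Call an expression homogeneous if its inner expressions are homogeneous and its terms all have the same degree. By induction, $\chi$ vanishes on all letters of a reduced homogeneous expression. A homogeneous expression is its own only component. So it suffices to show, by induction, that the components of an inhomogeneous $y$ have size less than $|y|$.

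Let $y_j$ be an inhomogeneous inner expression. By the geometric series, each component of $y_j^{-1}$ is a finite sum of products of components of $y_j$ and the inverse of the lowest one. These components have expressions of size less than $|y_j|$. Ordinals below $\omega^{|y_j|}$ are closed under natural sum, so each component of $y_j^{-1}$ is a finite sum of terms of size less than $\omega^{|y_j|}$.

It follows that an expression for a component of $y$ is obtained as follows. Each term with an inhomogeneous inner expression is replaced by finitely many smaller terms, and the other terms are deleted if they have the wrong degree. At least one term is replaced or deleted, so the size drops.
\end{proof}

\begin{lemma}\label{lem:support} Fix a bi-invariant ordering of $\Gamma$. If the support of $x\in D(\Gamma)$ lies in a coset $H\gamma$ of a subgroup $H$, then $x\in D(H)\gamma$.
\end{lemma}
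\begin{proof} We induct on the size of $x\ne 0$. After translating, $x$ has a reduced expression of least size. Let $\Lambda$ be generated by its letters. We may replace $H\gamma$ by its intersection with $\Lambda$, and we may assume $\Lambda\ne1$. A nontrivial finitely generated bi-ordered group has a nonzero monotone homomorphism $\chi$ to $\rr$. By Lemma~\ref{lem:size}, the components of $x$ are smaller than $x$.

Translate again so that $\gamma=1$. By induction, the components lie in $B=D(H\cap N)*\chi(H)$. The ring $D(N)*\chi(\Lambda)$ is a free right $B$--module with a homogeneous basis $\{b_i\}$. Write $px=q$ with $p=\sum b_ip_i\ne0$, $q=\sum b_iq_i$, and $p_i,q_i\in B$. Comparing components gives $p_ix=q_i$ for all $i$. Thus $x\in D(H)$.
\end{proof}

\subsection{The exterior of the slice disk}

Assume statement (1) of Theorem~\ref{thm:main}. The disk has a normal bundle~\cite{freedman-quinn}. Its exterior $W$ is a homology circle, bounded by the $0$--surgery $M$ on $K$. The fiber of $M$ is the union of a planar surface $\Sigma_0$ and the fibers $\Sigma_i$ of the $K_i$. The monodromy is the identity on $\Sigma_0$ and is generic on each $\Sigma_i$. We use $g_i$, $F_i$, $\lambda_i$, $\varphi_i$, $E_i$, $V_i$, $A_i$ for the objects attached to $\Sigma_i$. The base point and the connecting arcs are chosen in $\Sigma_0$.

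Write $\pi_1(W)=G\rtimes\langle t\rangle$, where $t$ is the meridian through the base point. Let $\tau$ be conjugation by $t$, with conventions chosen so that it induces $\varphi_i$ on $F_i$. Let $\widetilde W$ be the infinite cyclic cover. By Milnor~\cite{milnor}, $H_*(\widetilde W;\qq)$ is finite-dimensional and $t-1$ is invertible on it in positive degrees. Also, the kernel of
\begin{equation}\label{eq:milnor} \bigoplus_iH_1(\Sigma_i;\qq)\to H_1(G;\qq)\end{equation}
is isotropic for the intersection form. Since $H_1(\Sigma_i;\qq)$ is irreducible and is not isotropic, it injects. Thus
$$\Gamma=G\Big/\bigcap_kG_k$$
and its quotients $\Gamma/\Gamma_k$, $k\ge2$, are coefficient systems for every $\varphi_i$. We write $\cc[[\,\cdot\,]]$ for the completion of a group algebra at its augmentation ideal.

\begin{lemma}\label{lem:disk} \
\begin{enumerate}
\item If $g_i\geq2$, then over $D(\Gamma)$ there is a $t$--equivariant isomorphism $V_i\cong V_j$ for some $j\neq i$.
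\item Each map $\cc[[F_i]]\to\cc[[\Gamma]]$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof} The class of $\lambda_i$ in $\bigwedge^2H_1(G;\qq)$ is nonzero and fixed by $t$. The kernel of the commutator map from this space to $(G_2/G_3)\otimes\qq$ is a quotient of $H_2(\widetilde W;\qq)$, so it has no fixed vectors. Hence $\lambda_i\notin G_3$.

Let $D$ be $D(\Gamma)$ or $D(\Gamma/\Gamma_k)$ with $k\ge3$. Let $\mathcal R=D[t^{\pm1};\tau]$, a principal ideal domain, with quotient field $\mathcal Q$. A square matrix over $\zz\pi_1(W)$ with invertible augmentation is invertible over $\mathcal Q$. For the nilpotent quotients this is Strebel's lemma; see~\cite[Section 2]{cot}. It follows for $\Gamma$ by applying Lemma~\ref{lem:approx} to a vector in the kernel. Since $H_*(W,S^1;\zz)=0$, we get $H_*(W;\mathcal Q)=0$.

The exterior of $K_i$ has first homology $V_i$ with $\mathcal R$ coefficients. Its boundary is $\mathcal R$--acyclic, because $\lambda_i\ne1$ in $D$. By Lemma~\ref{lem:duality}, $V_i$ has a nonsingular linking form. If $g_i\ge2$, a submodule of dimension one would have an annihilator of dimension $2g_i-2$. So Lemma~\ref{lem:simple} shows that $V_i$ is a simple $\mathcal R$--module. This is obvious if $g_i=1$. Next,
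$$H_1(M;\mathcal R)=H_1(\Sigma_0;D)\oplus\bigoplus_iV_i.$$
The first summand has only one-dimensional composition factors, since the monodromy is the identity on $\Sigma_0$. Let $P=P^\perp$ be the kernel of the map to $H_1(W;\mathcal R)$. The quotient by $P$ is dual to $P$. So the self-dual simple module $V_i$ occurs an even number of times as a composition factor of $H_1(M;\mathcal R)$. This proves (1).

As $V_i$ is simple and not isotropic, it meets $P$ trivially. Therefore
\begin{equation}\label{eq:inj} E_i\to D\otimes_{\cc G}I(G)\quad\text{is injective.}\end{equation}

Suppose that (2) fails. Take a nonzero element $f$ of the kernel whose order in the augmentation filtration is least. Write $f=\sum f_l(a_l-1)$, where the $a_l$ are a basis of $F_i$. Some nonzero $f_l$ has smaller order than $f$. It therefore has nonzero image in $R=\cc[[\Gamma/\Gamma_k]]$ for some $k\ge3$.

Let $\mm$ be the maximal ideal of $R$. The graded ring of $R$ is the enveloping algebra of a finite-dimensional Lie algebra~\cite{quillen}. Hence $R$ is a Noetherian domain and its Rees ring $\bigoplus\mm^j$ is Noetherian~\cite[Chapter II]{li}. The Rees ring of the ideal $\mm R[t^{\pm1};\tau]$ is a skew Laurent extension of this one, so the Artin--Rees lemma holds for that ideal.

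The module $L=R\otimes_{\cc G}I(G)$ is finitely generated over $R[t^{\pm1};\tau]$. By~\eqref{eq:inj}, it contains $L_0=R\otimes_{\cc F_i}I(F_i)\cong R^{2g_i}$ as a submodule. Consider the nonzero element $y=\sum f_l\otimes(a_l-1)\in L_0$. The natural map $I(G)\to L/\mm^jL$ factors through $I(G)/I(G)^{j+1}$, and it sends the class of $f$ to that of $y$. Since $f$ vanishes in $\cc[[G]]=\cc[[\Gamma]]$, we have $y\in\mm^jL$ for all $j$. By Artin--Rees, $y\in\bigcap_j\mm^jL_0=0$. This is a contradiction.
\end{proof}

In particular, we may regard the $F_i$ as subgroups of $\Gamma$. Renumber so that $g_1\ge2$ and $V_1\cong V_2$, assuming that some summand has genus at least two.

\begin{lemma}\label{lem:descent} There are $m\ge1$, $s\in\Gamma$, and a finitely generated subgroup $\Lambda_0\subset\Gamma$ containing $F_1$, $sF_2s^{-1}$ and $\tau^m(s)s^{-1}$, such that the inclusions of $F_1$ and $sF_2s^{-1}$ in $\Lambda_0$ are both isomorphisms on $H_1(\,\cdot\,;\qq)$.
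\end{lemma}
\begin{proof} An {\it intertwiner} is a matrix $X$ over $D(\Gamma)$ such that the map $E_1\to E_2$, $v\mapsto vX$, commutes with some positive power of $t$ and is nonzero on $V_1$. Intertwiners exist, since $E_1$ is the direct sum of $V_1$ and the invariant line spanned by $1\otimes(\lambda_1-1)$.

Choose $X$ so that the natural sum of the sizes of its entries is least. Say that it commutes with $t^m$, and let $B_i\in GL(\zz F_i)$ be the Jacobian of $\varphi_i^m$. Then $B_1X=\tau^m(X)B_2$. Fix an ordering of $\Gamma$, and choose $s$ in the support of an entry of $X$. Put
$$F_2'=sF_2s^{-1},\qquad B_2'=sB_2s^{-1},\qquad u=\tau^m(s)s^{-1},\qquad Y=Xs^{-1}.$$
Then $Y$ is fixed by the operator $T(Y)=B_1^{-1}\tau^m(Y)uB_2'$.

\vskip.05in\noindent{\bf Step 1: an invariant subgroup.} A {\it carrier} is a coset $\Lambda\gamma$ that is preserved by $F_1$ on the left and by $F_2$ on the right, and such that the entries of $X$ lie in $D(\Lambda)\gamma$. By Lemma~\ref{lem:support}, the last condition says that the coset contains the support of $X$. So there is a smallest carrier, and we write it as $\Lambda s$.

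The group $\Lambda$ is finitely generated, since $F_1$, $F_2'$ and $Y$ are defined over a finitely generated subgroup of it. The matrices $X$ and $\tau^m(X)=B_1XB_2^{-1}$ have the same carriers. Hence $\tau^m(\Lambda)=\Lambda$ and $u\in\Lambda$.

The images of $H_1(F_1;\qq)$ and $H_1(F_2';\qq)$ in $H_1(\Lambda;\qq)$ are irreducible under $\tau^m$. If they were different, Lemma~\ref{lem:simple}(2), applied to $\Lambda$ and $\varphi_1^m$, would show that $Y$ vanishes on $V_1$. So the two images are equal.

\vskip.05in\noindent{\bf Step 2: periodicity.} Let $C$ be the largest torsion-free abelian quotient of $\Lambda$ in which $F_1$ and $F_2'$ vanish, and grade by $C$. The operator $T$ sends degree $a$ to degree $\theta(a)=\tau^m(a)+[u]$. We claim that $\theta$ has finite order.

A nonzero matrix over $D(\Lambda)$ has a lowest component for each ordering of $C$. Only finitely many components arise in this way, since each entry is a quotient of two finite sums of homogeneous elements. If the matrix is periodic under $T$, then a power of $T$ permutes this finite set. So its lowest component is periodic, and so is the rest of the matrix.

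Now order $C$ by an embedding in $\rr$. The matrix $Y$ has only finitely many components below any given degree. Removing them one at a time, we see that all its components are periodic. Their degrees are periodic points of $\theta$, so they lie in one coset of the subgroup $C_0\subset C$ of $\tau^m$--periodic elements. Apply Lemma~\ref{lem:support} to $\Lambda$, with an ordering that refines that of $C$. It shows that the preimage of this coset, multiplied by $s$, is a carrier. By minimality, $C_0=C$. Thus a power of $\theta$ is a translation with a periodic point, and the claim follows.

\vskip.05in\noindent{\bf Step 3: minimality.} Write each nonzero entry of $Y$ as a reduced expression of least size times a group element. Let $\Lambda_0$ be generated by $F_1$, $F_2'$, the letters of these expressions, and these group elements. Then $\Lambda_0s$ is a carrier, so $\Lambda\subset\Lambda_0$.

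Suppose that $\chi\colon\Lambda_0\to\rr$ is nonzero and vanishes on $F_1$ and $F_2'$. Its restriction to $\Lambda$ factors through $C$. By Step 2, a power of $T$ preserves $\chi$--degrees, and therefore fixes every $\chi$--component $Y_a$ of $Y$. The space $V_1$ has a basis defined over $D(F_1)$, so some $Y_a$ is nonzero on $V_1$. Then $Y_as$ is an intertwiner.

If $\chi$ is nonzero on a letter, then $Y_a$ is smaller than $Y$ by Lemma~\ref{lem:size}. Otherwise each entry of $Y$ is homogeneous. Since $1$ is in the support of $Y$, some nonzero entry has degree zero. Since $\chi\ne0$, some other entry has nonzero degree. So $Y_a$ omits an entry, and again it is smaller than $Y$. Either case contradicts the choice of $X$.

Hence $F_1$ and $F_2'$ span $H_1(\Lambda_0;\qq)$. Their images are equal by Step 1, and each injects because it injects in $H_1(\Gamma;\qq)$.
\end{proof}

\subsection{Correspondences between character varieties}

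The remaining ingredient concerns only surfaces. Let $\mathcal A_i$, $\mathcal X_i$ and $z_i$ be as in Lemma~\ref{lem:char}, for the surface $\Sigma_i$.

\begin{theorem}\label{thm:corr} Let $\Sigma_1$ and $\Sigma_2$ have genus $g\ge2$ and one boundary component, and let $\varphi_1$ and $\varphi_2$ be mapping classes with no periodic curves. Suppose that a field $\kk$ contains $\mathcal A_1$ and $\mathcal A_2$ as $\cc$--subalgebras and is algebraic over each. Suppose also that an automorphism of $\kk$ induces $\varphi_i$ on $\mathcal A_i$ for $i=1,2$. Then there is a homeomorphism $h\colon\Sigma_1\to\Sigma_2$, possibly reversing orientation, with $h\varphi_1h^{-1}$ freely isotopic to $\varphi_2$. For every curve $\delta$, the function $\tr h(\delta)$ is algebraic over $\cc(z_1,\tr\delta)$.
\end{theorem}

\begin{proof} We may assume that $\kk$ is generated by $\mathcal A_1$ and $\mathcal A_2$.

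If $f\in\mathcal A_i$ is periodic up to a scalar, the finitely many curves in its expansion in the basis are periodic. So $f\in\cc[z_i]$. By unique factorization, every periodic prime divisor of $\mathcal X_i$ is defined by a polynomial in $z_i$, and every invariant rational function lies in $\cc(z_i)$. Applying this to the coefficients of minimal polynomials shows that each $z_i$ is algebraic over the field generated by the other.

Consider the prime divisors of $\mathcal X_2$ over which $\kk$ ramifies or over which an element of $\mathcal A_1$ has a pole. They form a finite invariant set. Hence there is a nonzero polynomial $p$, with $p(2)=0$, such that none of them meets $\mathcal X^\circ_2=\{p(z_2)\ne0\}$. Let $\mathcal C$ be the normalization of $\mathcal X_2^\circ$ in $\kk$. Then $\mathcal A_1\subset\cc[\mathcal C]$. By purity of the branch locus, $\mathcal C\to\mathcal X_2^\circ$ is finite \'etale. The same holds with the indices exchanged.

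For a pants decomposition $P$ of $\Sigma_i$, let $\kappa_i(P)$ be the algebraic closure of $\cc(z_i,P)$ in $\kk$. It has transcendence degree $k+1$, where $k=3g-2$. By Lemma~\ref{lem:char}, the trace of a curve lies in $\kappa_i(P)$ exactly when the curve belongs to $P$.

\vskip.05in\noindent{\bf Step 1: pants decompositions correspond.} Fix $P=\{\gamma_1,\ldots,\gamma_k\}$ on $\Sigma_2$. We will find $Q$ on $\Sigma_1$ with $\kappa_1(Q)=\kappa_2(P)$. Let $\Omega$ be an algebraic closure of $\kk$, and let $\bar\kappa\subset\Omega$ be the algebraic closure of $\cc(z_2,P)$. Let $\epsilon_j\in\bar\kappa$ be an eigenvalue of $\gamma_j$.

The generic character of $F_2$ is obtained by twisting from a character $x_0$ defined over $\bar\kappa$. A connected finite \'etale cover of a torus is dominated by the $d$th power map, for some $d$. Write the twisting parameters as $s_1^d,\ldots,s_k^d$, with $s_j\in\Omega$. Lemma~\ref{lem:char}(2) then gives
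$$\cc[\mathcal C]\subset\bar\kappa[s_1^{\pm1},\ldots,s_k^{\pm1}],$$
and the $s_j$ are algebraically independent over $\bar\kappa$.

No nonempty product $\Pi$ of distinct functions $(\tr\gamma_j)^2-4$ is a square in $\kk$. Otherwise, as $\mathcal C$ is unramified, $\Pi$ would have even order along every divisor of $\mathcal X_2^\circ$. It would then be a square in $\Frac\mathcal A_2$ times a polynomial in $z_2$. That is impossible, since $\cc(z_2,P)$ is algebraically closed in $\Frac\mathcal A_2$.

So for each $j$ there is an automorphism of $\Omega$ over $\kk$ that inverts $\epsilon_j$ and fixes the other $\epsilon_l$. It reverses the $j$th twist flow, preserves the others, and moves $x_0$ within its orbit. Since stabilizers are finite, it sends $s_j$ into $\bar\kappa^\times s_j^{-1}$ and every other $s_l$ into $\bar\kappa^\times s_l$. Therefore the set of exponents of any $f\in\cc[\mathcal C]$ is invariant under changing the sign of any one coordinate. Let $v$ be the discrete valuation given by minus the total degree in the $s_j$. We conclude that
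\begin{equation}\label{eq:bounded} f\in\cc[\mathcal C]\ \text{ and }\ v(f)\ge0\quad\text{imply}\quad f\in\kappa_2(P).\end{equation}

Over a finite extension of $\kk$, the generic character of $F_1$ comes from a representation. After extending $v$, we get an action of $F_1$ on the Bruhat--Tits tree. The boundary element fixes a vertex, because $z_1\in\bar\kappa$. The usual transversality construction~\cite{culler-shalen} gives a set $Q$ of disjoint curves, possibly empty, such that each component of $\Sigma_1\setminus Q$ has fundamental group fixing a vertex. By~\eqref{eq:bounded}, every curve that can be made disjoint from $Q$ has its trace in $\kappa_2(P)$.

Suppose that $Q$ is not a pants decomposition. Extend it to one, $Q'$, and choose a curve $\delta\notin Q'$ disjoint from $Q$. Then $z_1$, $\tr\delta$ and the traces of $Q'$ are $k+2$ algebraically independent elements of $\kappa_2(P)$, which is impossible. So $Q$ is a pants decomposition, and $\kappa_1(Q)=\kappa_2(P)$. By symmetry, this equation defines a bijection $P\leftrightarrow Q$.

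\vskip.05in\noindent{\bf Step 2: curves correspond.} Let $\gamma$ be a curve on $\Sigma_2$. The minimal polynomial of $\tr\gamma$ over $\Frac\mathcal A_1$ has coefficients in $\mathcal A_1\otimes_{\cc[z_1]}\cc(z_1)$. Let $\mu(\gamma)$ be the set of curves that occur when these coefficients are expanded in the basis. It is nonempty, since $\tr\gamma$ is not algebraic over $\cc(z_1)$.

By Lemma~\ref{lem:char}(2), an element of $\mathcal A_1$ that is algebraic over $\cc(z_1,Q)$ is a rational function of $z_1$ and the traces of $Q$. It is in fact a polynomial, because the trace map is onto. So $\tr\gamma\in\kappa_1(Q)$ exactly when $\mu(\gamma)\subset Q$. Define $\mu'$ in the same way for curves on $\Sigma_1$. For corresponding $P$ and $Q$ we obtain
$$\gamma\in P\iff\mu(\gamma)\subset Q,\qquad\qquad\delta\in Q\iff\mu'(\delta)\subset P.$$

If $\delta\in\mu(\gamma)$ and $\gamma'\in\mu'(\delta)$, then every pants decomposition containing $\gamma$ contains $\gamma'$. Thus $\gamma'=\gamma$. By symmetry, $\mu$ and $\mu'$ are inverse bijections between the sets of curves. They preserve disjointness, since they preserve pants decompositions. They also intertwine $\varphi_1$ and $\varphi_2$, by construction. Lemma~\ref{lem:mcg}(1) now provides $h$, and the last assertion holds because $\mu(h\delta)=\{\delta\}$.
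\end{proof}

\subsection{Proof of necessity} If all the $K_i$ have genus one, they are figure-eight knots. Their number is then even by the Fox--Milnor condition, and $4_1=-4_1$. Otherwise, take $m$, $s$ and $\Lambda_0$ from Lemma~\ref{lem:descent}. We will show that $K_2=-K_1$. The remaining summands then satisfy (1), and the theorem follows by induction on $r$.

Put $F_2'=sF_2s^{-1}$. The maps from $\cc[[F_1]]$ and $\cc[[F_2']]$ to $\cc[[\Lambda_0]]$ are onto by Lemma~\ref{lem:descent}, and they are injective by Lemma~\ref{lem:disk}(2). So the three algebras agree.

Let $\mathcal O$ be the completed local ring of $\operatorname{Hom}(F_1,SL_2)$ at the trivial representation, with maximal ideal $\mathfrak n$. It depends only on the Malcev completion, so it is also the corresponding ring for $F_2'$. The universal representation extends to $\rho\colon\Lambda_0\to SL_2(\mathcal O)$, and taking traces embeds $\mathcal A_1$ and $\mathcal A_2$ in $\mathcal O$.

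The automorphism $\tau^m$ acts on $\cc[[F_1]]$, and hence on $\mathcal O$. It induces $\varphi_1^m$ on $\mathcal A_1$. On $F_2'$ it agrees with $\varphi_2^m$ up to conjugation by $\tau^m(s)s^{-1}\in\Lambda_0$, so it induces $\varphi_2^m$ on $\mathcal A_2$.

We check that $\mathcal A_2$ is algebraic over $\mathcal A_1$. Let $d$ be a derivation of $\Frac\mathcal O$ that vanishes on $\mathcal A_1$. Then $\gamma\mapsto(d\rho(\gamma))\rho(\gamma)^{-1}$ is a cocycle on $\Lambda_0$. Its restriction to $F_1$ is a coboundary, since $\rho|_{F_1}$ is absolutely irreducible and $d$ kills its character. Subtract this coboundary. As $\Lambda_0$ is finitely generated, we can clear denominators to get a cocycle with entries in $\mathcal O$ that vanishes on $F_1$.

If this cocycle is zero modulo $\mathfrak n^j$, then modulo $\mathfrak n^{j+1}$ it is a homomorphism to a complex vector space. That homomorphism vanishes on $F_1$, so it is zero by Lemma~\ref{lem:descent}. Thus the cocycle is zero, and $d$ kills all traces. In characteristic zero this proves the algebraicity. The same argument applies with the indices exchanged.

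Theorem~\ref{thm:corr} now gives $h\colon\Sigma_1\to\Sigma_2$ with $h\varphi_1^mh^{-1}=\varphi_2^m$. It remains to find the effect of $h$ on homology. Let $\iota\colon H_1(\Sigma_1;\qq)\to H_1(\Sigma_2;\qq)$ be the identification through $H_1(\Lambda_0;\qq)$. It is also the identification through $H_1(G;\qq)$. So $\iota$ intertwines the monodromies. It reverses the sign of the intersection form, because the kernel of~\eqref{eq:milnor} is isotropic.

Let $\delta$ be a nonseparating curve, and suppose that $h_*[\delta]$ and $\iota[\delta]$ are linearly independent. The tangent space of $\mathcal O$ consists of the linear maps $w\colon H_1(\Sigma_1;\cc)\to\mathfrak{sl}_2$. Let $a_l,b_l$ be a symplectic basis. The lowest terms of $\tr\delta-2$, $\tr h(\delta)-2$ and $z_1-2$ are, up to a factor of $\frac12$,
$$\tr\big(w(\delta)^2\big),\qquad\tr\big(w(\iota^{-1}h_*\delta)^2\big),\qquad\tr\Big(\big(\textstyle\sum_l[w(a_l),w(b_l)]\big)^2\Big).$$
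On diagonal $w$, the first two take arbitrary values while the third vanishes. The third does not vanish identically. Hence the three forms are algebraically independent, and so are the three power series. This contradicts the last assertion of Theorem~\ref{thm:corr}.

Thus $h_*[\delta]$ is proportional to $\iota[\delta]$ for every nonseparating $\delta$, and $h_*$ is a rational multiple of $\iota$. It follows that $h$ reverses orientation, and that $h\varphi_1h^{-1}$ and $\varphi_2$ agree on homology. By Lemma~\ref{lem:mcg}(2), they are freely isotopic.

We obtain an orientation-reversing homeomorphism between the exteriors of $K_1$ and $K_2$ that commutes with the projections to the circle. By the theorem of Gordon and Luecke~\cite{gordon-luecke}, it extends over $S^3$. The extension reverses the orientations of both the sphere and the knot. Hence $K_2=-K_1$.\qed

\begin{thebibliography}{99}

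\bibitem{abe-tagami} T.~Abe and K.~Tagami, {\em Fibered knots with the same $0$-surgery and the slice-ribbon conjecture}, Math. Res. Lett. {\bf 23} (2016), 303--323.

\bibitem{baker} K.~Baker, {\em A note on the concordance of fibered knots}, J. Topol. {\bf 9} (2016), 1--4.

\bibitem{casson-gordon} A.~Casson and C.~Gordon, {\em A loop theorem for duality spaces and fibred ribbon knots}, Invent. Math. {\bf 74} (1983), 119--137.

\bibitem{charles-marche} L.~Charles and J.~March\'e, {\em Multicurves and regular functions on the representation variety of a surface in $SU(2)$}, Comment. Math. Helv. {\bf 87} (2012), 409--431.

\bibitem{cot} T.~Cochran, K.~Orr and P.~Teichner, {\em Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. {\bf 157} (2003), 433--519.

\bibitem{culler-shalen} M.~Culler and P.~Shalen, {\em Varieties of group representations and splittings of $3$-manifolds}, Ann. of Math. {\bf 117} (1983), 109--146.

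\bibitem{dhs} W.~Dicks, D.~Herbera and J.~S\'anchez, {\em On a theorem of Ian Hughes about division rings of fractions}, Comm. Algebra {\bf 32} (2004), 1127--1149.

\bibitem{eizenbud-lichtman} A.~Eizenbud and A.~Lichtman, {\em On embedding of group rings of residually torsion free nilpotent groups into skew fields}, Trans. Amer. Math. Soc. {\bf 299} (1987), 373--386.

\bibitem{freedman-quinn} M.~Freedman and F.~Quinn, {\em Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem{gordon-luecke} C.~Gordon and J.~Luecke, {\em Knots are determined by their complements}, J. Amer. Math. Soc. {\bf 2} (1989), 371--415.

\bibitem{hughes} I.~Hughes, {\em Division rings of fractions for group rings}, Comm. Pure Appl. Math. {\bf 23} (1970), 181--188.

\bibitem{ivanov-book} N.~Ivanov, {\em Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. {\bf 115}, Amer. Math. Soc., 1992.

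\bibitem{ivanov} N.~Ivanov, {\em Automorphisms of complexes of curves and of Teichm\"uller spaces}, Internat. Math. Res. Notices (1997), 651--666.

\bibitem{jl} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, {\em The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. {\bf 376} (2020), 1741--1793.

\bibitem{li} H.~Li and F.~Van Oystaeyen, {\em Zariskian filtrations}, Kluwer, 1996.

\bibitem{lisca} P.~Lisca, {\em Sums of lens spaces bounding rational balls}, Algebr. Geom. Topol. {\bf 7} (2007), 2141--2164.

\bibitem{livingston} C.~Livingston, {\em Signature functions of knots}, Proc. Amer. Math. Soc. {\bf 146} (2018).

\bibitem{marche-simon} J.~March\'e and C.-L.~Simon, {\em Automorphisms of character varieties}, Ann. H. Lebesgue {\bf 4} (2021), 591--603.

\bibitem{milnor} J.~Milnor, {\em Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968, 115--133.

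\bibitem{miyazaki} K.~Miyazaki, {\em Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. {\bf 341} (1994), 1--44.

\bibitem{morton} H.~Morton, {\em Fibred knots with a given Alexander polynomial}, Knots, braids and singularities, Monogr. Enseign. Math. {\bf 31} (1983), 205--222.

\bibitem{park-powell} J.~Park and M.~Powell, {\em A ribbon obstruction and derivatives of knots}, arXiv:1802.00582.

\bibitem{przytycki-sikora} J.~Przytycki and A.~Sikora, {\em On skein algebras and $Sl_2(\cc)$-character varieties}, Topology {\bf 39} (2000), 115--148.

\bibitem{quillen} D.~Quillen, {\em On the associated graded ring of a group ring}, J. Algebra {\bf 10} (1968), 411--418.

\end{thebibliography}
\end{document}
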